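\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{qn}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
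\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[Isotropy and maximal abelian extensions]{Isotropy and points of abelian varieties over maximal abelian extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a function field $K$ in at least two variables over a field of characteristic zero, or in one variable over $\C$. We construct a non-zero abelian variety over $K$ with only finitely many points over the maximal abelian extension $K^{\ab}$. The question of Frey and Jarden therefore has a negative answer for all these fields, among them $\Q(s,t)$, and $K^{\ab}$ is not ample. We also show that a very general curve of genus at least three is not dominated by any abelian cover of the line. The obstruction is the isotropy condition which Mumford found for rational equivalence, and which Sheridan and Smith used for Lagrangian cobordism.
\end{abstract}

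\maketitle

\section{Introduction}

\subsection{Context}
Let $K$ be a field of characteristic zero and $K^\ab$ its maximal abelian extension. In 1974, Frey and Jarden \cite{FJ} proved that every elliptic curve over $\Q$ has infinite rank over $\Q^\ab$, and asked what happens in higher dimension. The question makes sense for any $K$:

\begin{qn}\label{qn:FJ}
Does $A(K^\ab)$ have infinite rank for every non-zero abelian variety $A$ over $K$?
\end{qn}

Rosen--Wong \cite{RW} and Petersen \cite{Petersen} obtained infinite rank for Jacobians of cyclic, respectively abelian, covers of $\bP^1$; see \cite{IL} for further cases. These constructions rest on Hilbert irreducibility, so they are as much at home over function fields as over number fields.

Question \ref{qn:FJ} also tests a basic problem in field arithmetic. Following Pop \cite{Pop}, a field is \emph{ample} (or \emph{large}) if every smooth curve over it with one rational point has infinitely many. Ampleness of $\Q^\ab$ would imply Shafarevich's conjecture on its absolute Galois group; see the survey \cite{BSF}. Fehm and Petersen \cite{FP} proved that non-zero abelian varieties over an ample field of characteristic zero have infinite rank, so Question \ref{qn:FJ} has a positive answer whenever $K^\ab$ is ample. To our knowledge, neither question had been decided for any finitely generated field of characteristic zero, or for any function field over $\C$.

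\subsection{Abelian points}
Our main result decides both questions for a large class of fields.

\begin{main}\label{thm:main}
Let $K$ be a finitely generated extension of a field $k$ of characteristic zero. Suppose that either
\begin{enumerate}
\item[(i)] $\trdeg(K/k)\ge 2$, or
\item[(ii)] $\trdeg(K/k)=1$ and $k$ has infinite transcendence degree over $\Q$.
\end{enumerate}
Then there is a non-zero abelian variety $A$ over $K$ such that $A(K^\ab)$ is finite.
\end{main}

This covers every finitely generated field of transcendence degree $\ge 2$ over $\Q$, and the function field of every complex variety of positive dimension. Taking a smooth curve through the origin of $A$, we obtain:

\begin{cor}
For $K$ as in Theorem \ref{thm:main}, the field $K^\ab$ is not ample. In particular it is not pseudo algebraically closed.
\end{cor}

\begin{rmk}
The finitely generated fields of characteristic zero which we do \emph{not} treat are number fields and function fields of curves over number fields. In particular the original case $K=\Q$ of Question \ref{qn:FJ} remains open. The theorem does show that a positive answer there cannot come from an argument valid over all finitely generated fields.
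\end{rmk}

\subsection{Abelian covers of curves}
Zariski \cite{Zariski} showed that a very general complex curve of genus $\ge 7$ has no map to $\bP^1$ with solvable monodromy. He conjectured that it is not even dominated by a curve having such a map; see \cite{PS} for the difference between the two statements. Case (ii) of Theorem \ref{thm:main} comes from the abelian case of this conjecture. We call a curve \emph{very general} if its moduli point avoids the countably many proper subvarieties of $\mathcal{M}_g$ defined over $\Q$. An \emph{abelian cover} is a connected Galois cover with abelian group, with any ramification allowed.

\begin{main}\label{thm:curves}
Let $C$ be a very general complex curve of genus $g\ge 3$, and $D$ an abelian cover of a smooth projective curve of genus $h$. If there is a non-constant map $D\to J(C)$, then $h\ge g-2$. In particular, no abelian cover of $\bP^1$ dominates $C$.
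\end{main}

The last sentence is sharp, since curves of genus $\le 2$ are double covers of $\bP^1$. When $D$ is hyperelliptic the theorem is known from work of Pirola \cite{Pirola} and Naranjo--Pirola \cite[Theorem 1.4]{NP}, and our proof adapts the argument of \cite{NP}. Voisin \cite{Voisin}, Martin \cite{Martin} and Colombo--Martin--Naranjo--Pirola \cite{CMNP} exclude covers of $\bP^1$ with arbitrary monodromy from very general abelian varieties, provided the degree is small compared with the dimension. For Question \ref{qn:FJ} it is essential to allow covers of all degrees at once.

\subsection{Comments on proof of Theorem \ref{thm:main}}
Mumford \cite{Mumford} showed that a family of rationally equivalent $0$-cycles is isotropic for the trace of a holomorphic $2$-form. Sheridan and Smith \cite[Section 7]{SS} give this argument a linear form. In flux coordinates, a cobordism relation between Lagrangian surfaces confines them to a countable union of isotropic affine subspaces. For a single torus the coordinates fill a symplectic plane, so no two-parameter family of tori has constant cobordism class. We borrow this scheme: find linear coordinates on a family, show that a relation makes them isotropic in a plane, and show that they nevertheless vary in two directions.

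Our coordinates are components of the logarithm of a section of an abelian scheme. To differentiate them we need a flat summand $\bU$ of the Lie algebra, and unitary Shimura varieties provide one. A point defined over an abelian extension can be decomposed according to the characters $\chi$ of the Galois group. If we pair a coordinate in the $\chi$-eigenspace with one in the $\chi^{-1}$-eigenspace, then the area form of the resulting plane is Galois invariant, so it descends to the ground field. We arrange that it has to vanish there. The coordinates then trace out a curve, \emph{however large the degree of the extension}, and this is incompatible with the monodromy of $\bU$.

Two points need care. First, the summand $\bU$ is cut out by a CM field $E$ of endomorphisms, and it could happen that $\chi$ is visible in $\bU$ while $\chi^{-1}$ is not. We prevent this by choosing $E$ linearly disjoint from $\Q^\ab$. Second, the given field $K$ may carry many $2$-forms. We pass to a finite extension, the function field of a complete intersection on which the relevant classes vanish, and return to $K$ by Weil restriction.

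\subsection{Plan}
Section \ref{sec:family} constructs the abelian scheme. In Section \ref{sec:forms} we attach $1$-forms to its points and prove that they have rank at least two. Section \ref{sec:trace} contains the isotropy argument, and Section \ref{sec:sections} produces varieties to which it applies. Theorem \ref{thm:curves} is proved in Section \ref{sec:curves}, which is independent of the earlier sections. We deduce Theorem \ref{thm:main} in Section \ref{sec:proof}, and discuss the remaining cases in Section \ref{sec:limits}.

\section{An abelian scheme with a flat summand}\label{sec:family}

This section collects standard facts about one unitary Shimura variety. Only the choice of field is particular to our problem.

\subsection{The field of endomorphisms}

\begin{lem}\label{lem:field}
There is a CM field $E$ of degree six such that $E\otimes_\Q\Q(\zeta)$ is a field for every root of unity $\zeta$.
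\end{lem}

\begin{proof}
Let $F$ be a totally real cubic field which is not Galois over $\Q$. Choose a rational prime which splits completely in $F$, and a totally positive $\delta\in F$ whose valuations at the three primes above it are $1,0,0$. Set $E=F(\sqrt{-\delta})$.

If $E$ contained a quadratic field $\Q(\sqrt r)$, then $-\delta/r$ would be a square in $F$, and the three valuations would have the same parity. A cubic subfield of a CM field is totally real, so the only one in $E$ is $F$. Neither $F$ nor $E$ is abelian over $\Q$. Hence $E\cap\Q(\zeta)=\Q$, and this gives linear disjointness because $\Q(\zeta)/\Q$ is Galois.
\end{proof}

We fix such $E$ and $F$ from now on.

\begin{cor}\label{cor:chars}
Let $G$ be a finite abelian group, $M$ a non-zero $E[G]$-module, and $\sigma:E\to\C$ an embedding. There is a character $\chi$ of $G$ such that both $\chi$ and $\chi^{-1}$ occur in $M\otimes_{E,\sigma}\C$.
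\end{cor}

\begin{proof}
The algebra $\Q[G]$ is a product of cyclotomic fields. By Lemma \ref{lem:field}, every simple $E[G]$-module therefore has the form $E\otimes_\Q N$ for a rational representation $N$ of $G$. So $M\otimes_{E,\sigma}\C$ contains $N\otimes_\Q\C$ for some $N\ne0$, and the characters occurring in the latter are permuted by complex conjugation.
\end{proof}

\subsection{The family}

\begin{cons}\label{cons:family}
Choose $\lambda\in F$ which is positive at exactly one real place, and equip $E^6$ with the Hermitian form $\mathrm{diag}(1,1,1,-\lambda,-\lambda,-\lambda)$. This has signature $(3,3)$ at one real place of $F$ and is definite at the other two. Let $\Gamma\subset \mathrm{SL}_6(\cO_E)$ be a principal congruence subgroup of level $\ge3$ in its special unitary group. Then $\Gamma$ is a torsion-free lattice in $\mathrm{SU}(3,3)$, and it is cocompact because the form is anisotropic. The quotient
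\[ B=\Gamma\backslash\mathcal{D} \]
of the associated bounded symmetric domain is a smooth projective variety of dimension $9$.

By Shimura's construction \cite{Shimura}, $B$ carries a polarized abelian scheme $\cA\to B$ of relative dimension $18$, with an action of $\cO_E$, whose first homology is the local system defined by the $\Gamma$-module $\cO_E^6$. The signature at a real place of $F$ records the multiplicities in $\Lie\cA$ of the two embeddings of $E$ above that place. Since $B$ is a component of a fine moduli scheme of PEL type, $B$, $\cA$ and the action of $\cO_E$ are defined over a number field $k_B\subset\C$.
\end{cons}

Let $\bH$ be the local system of $E$-vector spaces with fibres $H_1(\cA_b;\Q)$. Fix a definite place, and let $\sigma:E\to\C$ be the embedding above it which has multiplicity six in $\Lie\cA$. We set
\[ \bU=\bH\otimes_{E,\sigma}\C,\qquad \bV=\bH\otimes_E\bH. \]
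On $\sigma$-eigenspaces, the natural surjection $\bH\otimes_\Q\cO_B\to\Lie\cA$ is a surjection between bundles of rank six. It therefore gives an isomorphism
\begin{equation}\label{eq:flat}
\bU\otimes_\C\cO_B\;\simeq\;(\Lie\cA)_\sigma,
\end{equation}
under which the $\sigma$-components of periods are flat sections. We keep the same notation for pullbacks of these local systems.

\subsection{Monodromy and cohomology}
We use the following consequence of Matsushima's formula and the vanishing of $(\mathfrak{g},K)$-cohomology below the real rank \cite[Chapters V and VII]{BW}.

\begin{thm}[Borel--Wallach]\label{thm:BW}
Let $\Gamma$ be a cocompact lattice in a connected simple Lie group with finite centre and real rank $r$. If $W$ is a finite-dimensional unitary representation of $\Gamma$ with $W^\Gamma=0$, then $H^i(\Gamma;W)=0$ for $i<r$.
\end{thm}

\begin{lem}\label{lem:mono}
Let $\Gamma'\subset\Gamma$ be a subgroup of finite index.
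\begin{enumerate}
\item[(a)] The representation of $\Gamma'$ defining $\bU$ is faithful, unitary, irreducible and of determinant one.
\item[(b)] The group $\Gamma'$ fixes no non-zero vector of $\bV$, and $[\Gamma',\Gamma']$ fixes no non-zero vector of $\bH$.
\item[(c)] We have $H^i(B;\bV)=0$ for $i\le2$.
\end{enumerate}
\end{lem}

\begin{proof}
By Borel's density theorem, $\Gamma'$ is Zariski dense in the algebraic group $\mathrm{SL}_6$ over $E$. Hence so is its commutator subgroup. This gives (b) and the irreducibility in (a). The rest of (a) is immediate, since $\sigma$ lies over a definite place. For (c), observe that
\[ H^i(B;\bV)\otimes_{E,\sigma}\C=H^i(\Gamma;\bU\otimes\bU). \]
The right-hand side vanishes for $i\le2$ by (a), (b) and Theorem \ref{thm:BW}, because $\mathrm{SU}(3,3)$ has real rank three.
\end{proof}

\section{One-forms attached to points}\label{sec:forms}

\begin{defn}
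A \emph{big $B$-variety} is a smooth connected complex projective variety $Z$ with a morphism $p:Z\to B$, such that $\dim p(Z)\ge2$ and $p_*\pi_1(Z)$ has finite index in $\Gamma$.
\end{defn}

A smooth connected projective variety which maps onto a big $B$-variety is again big. Throughout this section $Z$ is a big $B$-variety. Since $Z$ is smooth and abelian varieties contain no rational curves, every rational section of $p^*\cA$ is regular. Thus $\cA(Z)=\cA(\C(Z))$.

\subsection{Logarithms}
Let $y\in\cA(Z)$. Locally on $Z$ we may write $y=\exp(\tilde y)$, where $\tilde y$ is a holomorphic section of $p^*\Lie\cA$. Two choices of $\tilde y$ differ by a period, and these differences form a cocycle representing a class
\[ [y]\in H^1(Z;\bH). \]
By \eqref{eq:flat}, the component $\tilde y_\sigma$ is a holomorphic section of the flat bundle $\bU$, well defined up to a flat section. Its derivative is therefore a global closed holomorphic form
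\[ \phi_y=\nabla\tilde y_\sigma\in H^0(Z,\Omega^1_Z\otimes\bU). \]
By construction the de Rham class of $\phi_y$ is, up to a universal sign, the image of $[y]$ in $H^1(Z;\bU)=H^1(Z;\bH)\otimes_{E,\sigma}\C$. Also $\phi_{ey}=\sigma(e)\phi_y$ for $e\in\cO_E$. Writing $M(Z)=\cA(Z)\otimes\Q$, we obtain a $\C$-linear map
\begin{equation}\label{eq:phi}
M(Z)\otimes_{E,\sigma}\C\longrightarrow H^0(Z,\Omega^1_Z\otimes\bU),\qquad u\longmapsto\phi_u.
\end{equation}

\begin{lem}\label{lem:inj}
The map \eqref{eq:phi} is injective.
\end{lem}

\begin{proof}
By Lemma \ref{lem:mono}(b), $\bH$ has no non-zero global section on $Z$, so $p^*\cA$ has no constant part. The Lang--N\'eron theorem \cite{LN} then says that $\cA(Z)$ is finitely generated. By the exponential sequence, the sections whose integral class vanishes form a quotient of the vector space $H^0(Z,p^*\Lie\cA)$. They form a divisible subgroup of a finitely generated group, so they are zero. It follows that the $E$-linear map $M(Z)\to H^1(Z;\bH)$ is injective. It stays injective after extending scalars along $\sigma$, and it then factors through \eqref{eq:phi}.
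\end{proof}

\subsection{Forms of rank one}
We regard a $\bU$-valued $1$-form as a bundle map $T_Z\to\bU\otimes\cO_Z$. The next lemma is a theorem of Castelnuovo--de Franchis type; compare \cite{Beauville} for local systems of rank one. As in proofs of Ax--Schanuel theorems, beginning with \cite{Ax}, we obtain a rational first integral from the coefficients of a differential equation.

\begin{lem}\label{lem:rank}
Every non-zero closed form $\phi\in H^0(Z,\Omega^1_Z\otimes\bU)$ has rank at least two at a general point of $Z$.
\end{lem}

\begin{proof}
Suppose that $\phi$ has generic rank one. Near a general point, trivialize $\bU$ by a flat frame of determinant one. By the constant rank theorem we have $\phi=d(\Psi\circ t)$, where $t$ is a submersion to a disc and $\Psi$ is a holomorphic map from that disc to $\C^6$.

The Wronskian $W=\det(\Psi',\Psi'',\dots,\Psi^{(6)})$ is not identically zero. Otherwise some non-zero flat linear form would annihilate $\phi$ locally, and hence on the whole universal cover. The flat linear forms with this property form a subrepresentation, so irreducibility of $\bU$ would give $\phi=0$.

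Choose a rational vector field $\partial$ on $Z$ with $\phi(\partial)\neq0$. Define meromorphic sections of $\bU$, and a rational function, by
\[ v_i=\nabla_\partial^{\,i}\big(\phi(\partial)\big)\quad(i\ge0),\qquad w=\det(v_0,\dots,v_5). \]
Locally, $v_i$ equals $(\partial t)^{i+1}\Psi^{(i+1)}(t)$ plus a combination of $\Psi'(t),\dots,\Psi^{(i)}(t)$. Therefore
\[ w=W(t)\,(\partial t)^{21}. \]
This shows that $w\ne0$, and that multiplying $\partial$ by a function multiplies $w$ by the $21$st power of that function. We replace $Z$ by a smooth projective generically finite cover on which $w$ has a $21$st root; this is still a big $B$-variety. After rescaling $\partial$ we may then assume that $w=1$.

Now $\partial t$ is a function of $t$ alone, so we can reparametrize the disc to achieve $\partial t=1$. Let $\omega$ be the rational $1$-form on $Z$ defined by $\phi=\omega\otimes v_0$. Locally we have $\omega=dt$ and $v_i=\Psi^{(i+1)}(t)$. By analytic continuation, the following identities hold on all of $Z$:
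\[ \nabla v_i=\omega\otimes v_{i+1},\qquad v_6=\sum_{i=0}^5 f_i\,v_i,\qquad df_i\wedge\omega=0, \]
where the $f_i$ are rational functions. Thus, in the meromorphic frame $v_0,\dots,v_5$, the connection is $d+\omega\,Q$, where $Q$ is the companion matrix with coefficients $f_i$. Let $Z^\circ$ be a dense Zariski open set on which $\omega$, the $f_i$ and the $v_i$ are all regular.

Suppose that all the $f_i$ are constant. Then $Q$ commutes with $d+\omega\,Q$, so it defines a flat endomorphism of $\bU$ on $Z^\circ$. A companion matrix of size six is not scalar, and $\pi_1(Z^\circ)$ maps onto $\pi_1(Z)$. This contradicts Schur's lemma.

So some $f=f_i$ is non-constant, and we shrink $Z^\circ$ so that $df$ has no zeros there. On a connected component $Y$ of a level set of $f|_{Z^\circ}$, the form $\omega$ vanishes, so the frame $v_0,\dots,v_5$ is flat. Since $\bU$ is a faithful representation, the map $\pi_1(Y)\to\Gamma$ is trivial. Hence $p|_Y$ lifts to the bounded domain $\mathcal{D}$, and it is constant because $Y$ is algebraic. It follows that $\dim p(Z)\le1$, a contradiction.
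\end{proof}

\section{Traces and isotropy}\label{sec:trace}

In this section we fix a big $B$-variety $X$, and give a criterion for $\cA(\C(X)^\ab)$ to be finite.

\subsection{Trace classes}

\begin{defn}
A \emph{trace class} on $X$ is a class of the form
\[ \pi_*\big([y]\cup[y']\big)\in H^2(X;\bV), \]
where $\pi:Z\to X$ is a generically finite surjective morphism from a smooth connected projective variety, $\pi_*$ is the Gysin map, and $y,y'\in\cA(Z)$.
\end{defn}

The following is Mumford's trace of a $2$-form, with coefficients in a flat bundle.

\begin{lem}\label{lem:trace}
Suppose that a finite group $G$ acts on $Z$ over $X$, making $\C(Z)/\C(X)$ Galois with group $G$. If $\pi_*([y]\cup[y'])=0$, then
\begin{equation}\label{eq:iso}
\sum_{\gamma\in G}\gamma^*\big(\phi_y\wedge\phi_{y'}\big)=0\qquad\text{in } H^0(Z,\Omega^2_Z\otimes\bU\otimes\bU).
\end{equation}
\end{lem}

\begin{proof}
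The pushforward of $\phi_y\wedge\phi_{y'}$ as a current is closed and of type $(2,0)$, so it is a holomorphic $2$-form $\tau$ on $X$ with values in $\bU\otimes\bU$. Over the locus where $\pi$ is an \'etale cover, $\tau$ is the sum over the sheets. Hence $\pi^*\tau$ is the left-hand side of \eqref{eq:iso}. The cohomology class of $\tau$ is the image of $\pi_*([y]\cup[y'])$ in $H^2(X;\bU\otimes\bU)$, so it vanishes. On a compact K\"ahler manifold, holomorphic forms with values in a unitary flat bundle are harmonic. Therefore $\tau=0$.
\end{proof}

\subsection{A criterion for finiteness}

\begin{prop}\label{prop:crit}
If every trace class on $X$ vanishes, then $\cA(\C(X)^\ab)$ is finite.
\end{prop}

\begin{proof}
Suppose there is a point of infinite order over a finite abelian extension of $\C(X)$, with group $G$. By equivariant resolution, this extension is the function field of a smooth projective $G$-variety $Z$ mapping to $X$. Then $Z$ is a big $B$-variety, and $M(Z)$ is a non-zero $E[G]$-module. By Corollary \ref{cor:chars} there are non-zero eigenvectors
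\[ u,\,u'\in M(Z)\otimes_{E,\sigma}\C \]
whose characters are mutually inverse. The form $\phi_u\wedge\phi_{u'}$ is therefore $G$-invariant. Equation \eqref{eq:iso} is bilinear, so it holds with $u,u'$ in place of $y,y'$, and it gives
\[ |G|\cdot\phi_u\wedge\phi_{u'}=0. \]

In a local flat frame, this says that every component of $\phi_u$ has zero wedge product with every component of $\phi_{u'}$. Both forms are non-zero by Lemma \ref{lem:inj}. Choosing one non-zero component of $\phi_{u'}$, we see that all components of $\phi_u$ are proportional to it at a general point. So $\phi_u$ has generic rank one, contradicting Lemma \ref{lem:rank}.

Thus $\cA(\C(X)^\ab)$ is a torsion group. The Galois action on torsion points is the monodromy action on $E^6/\cO_E^6$. Hence this group embeds in the fixed points of $[\Gamma',\Gamma']$, where $\Gamma'=p_*\pi_1(X)$. By Lemma \ref{lem:mono}(b) there are $\gamma_1,\dots,\gamma_m\in[\Gamma',\Gamma']$ such that the integral map $(\gamma_i-1)_i:E^6\to(E^6)^m$ is injective. The induced map on $E^6/\cO_E^6$ has finite kernel, which completes the proof.
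\end{proof}

\section{Complete intersections}\label{sec:sections}

The aim of this section is to prove the following.

\begin{prop}\label{prop:section}
Let $k_0\subset\C$ be a finitely generated field containing $k_B$. Let $X_0$ be a smooth, projective, geometrically connected variety of dimension $n\ge2$ over $k_0$. Then there is a smooth $n$-dimensional subvariety $X\subset X_0\times B$, defined over $k_0$ and mapping onto $X_0$, such that $X_\C$ is a big $B$-variety on which every trace class vanishes.
\end{prop}

\subsection{Dimension at least three}\label{subsec:three}
Embed $X_0\times B$ in a projective space over $k_0$. Let $Y$ be the result of taking eight successive smooth hyperplane sections defined over $k_0$, so that $\dim Y=n+1$. Let $P=|\cO_Y(2)|$, and let $P^\circ\subset P$ parametrize the smooth members $X_s$.

Each $X_s$ meets every closed subvariety of $X_0\times B$ of dimension at least $9$. Applying this to the fibres $\{x\}\times B$ shows that $X_s$ maps onto $X_0$. Applying it to the preimages of codimension-two linear sections of $B$ shows that the image of $X_s$ in $B$ has dimension at least two.

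The Lefschetz hyperplane theorem says that if $T'$ is a smooth ample divisor in a smooth projective variety $T$, then the pair $(T,T')$ is $(\dim T')$-connected. Hence $X_s$ is connected and $\pi_1(X_s)\simeq\pi_1(Y)\simeq\pi_1(X_0\times B)$, so $X_s$ is a big $B$-variety. By Lemma \ref{lem:mono}(c) and the K\"unneth formula, $H^i(X_0\times B;\bV)=0$ for $i\le2$. Since $\dim Y\ge3$, we deduce that
\begin{equation}\label{eq:vanY}
H^i(Y;\bV)=0\qquad\text{for } i\le2.
\end{equation}
If $n\ge3$, the same argument gives $H^2(X_s;\bV)=0$. In that case Proposition \ref{prop:section} holds with $X=X_s$ for any $s\in P^\circ(k_0)$.

\subsection{Surfaces}
Now let $n=2$. The group $H^2(X_s;\bV)$ need not vanish, and we use a Noether--Lefschetz argument instead. Let $\cR$ be the local system on $P^\circ$ with fibres $H^2(X_s;\bV)$.

\begin{lem}\label{lem:NL}
No non-zero class in a fibre of $\cR$ has finite orbit under $\pi_1(P^\circ)$.
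\end{lem}

\begin{proof}
The classes with finite orbit form a local subsystem $\cR'\subset\cR$. The discriminant $P\setminus P^\circ$ is an irreducible hypersurface, and a dense smooth open subset $\Delta$ of it parametrizes surfaces whose only singularity is one ordinary double point. Let $\nu:\Delta\to Y$ record the position of this point. It identifies $\Delta$ with a dense open subset of a projective bundle over $Y$, namely the conormal variety. So $\nu$ is surjective on fundamental groups.

Let $N\subset P^\circ$ be a thin punctured tubular neighbourhood of $\Delta$. The composite map $\pi_1(N)\to\pi_1(\Delta)\to\pi_1(Y)\to\Gamma$ is surjective. For $s\in N$, the surface $X_s$ contains a vanishing $2$-sphere, which lies in a small ball around the double point and is well defined up to isotopy and orientation. The local system $\bV$ is trivial on that ball. Evaluation on the sphere thus gives a map of local systems
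\[ \cR|_N\longrightarrow \epsilon\otimes\nu^*\bV, \]
where $\epsilon$ has rank one and monodromy in $\{\pm1\}$. By Lemma \ref{lem:mono}(b), no non-zero vector in the target has finite orbit. So $\cR'$ maps to zero.

By the Picard--Lefschetz formula, the monodromy around $\Delta$ fixes every class which evaluates to zero on the vanishing sphere. A meridian of $\Delta$ normally generates $\pi_1(P^\circ)$, so $\cR'$ is constant. Now $\bV$ is a semisimple local system of geometric origin. The global invariant cycle theorem \cite[6.2.8]{BBD} therefore says that every invariant class in $H^2(X_s;\bV)$ is restricted from the total space of the universal divisor over $P$. That total space is a projective bundle over $Y$, so its second cohomology with coefficients in $\bV$ is zero by \eqref{eq:vanY}. Hence $\cR'=0$.
\end{proof}

To find a suitable member defined over $k_0$, we follow Terasoma \cite{Terasoma} in using an $\ell$-adic form of Hilbert irreducibility \cite[\S10.6]{Serre}.

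\begin{thm}[Serre]\label{thm:serre}
Let $k_0$ be finitely generated over $\Q$, let $U$ be a dense open subset of a projective space over $k_0$, and let $\rho$ be a continuous finite-dimensional $\Q_\ell$-representation of $\pi_1^{\text{\'et}}(U)$. There is a point $s\in U(k_0)$ such that the representation of $\Gal(\bar k_0/k_0)$ obtained by specializing at $s$ has the same image as $\rho$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{prop:section} for $n=2$]
The local system $\bH\otimes\Q_\ell$ is the rational Tate module of $\cA$, so $\bV\otimes\Q_\ell$ comes from a lisse sheaf defined over $k_0$. By smooth and proper base change, the same is true of $\cR\otimes\Q_\ell$. Choose $s\in P^\circ(k_0)$ as in Theorem \ref{thm:serre} for this sheaf, and put $X=X_s$.

Let $c=\pi_*([y]\cup[y'])$ be a trace class on $X_\C$. The data $Z,\pi,y,y'$ are defined over some finitely generated extension $k_1\subset\C$ of $k_0$. The $\ell$-adic images of $[y]$ and $[y']$ are the Kummer classes of $y$ and $y'$, so they are fixed by $\Gal(\bar k_1/k_1)$. Cup product is Galois equivariant. So is $\pi_*$, with no Tate twist because $\dim Z=\dim X$. Hence $c$ is fixed by $\Gal(\bar k_1/k_1)$.

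This group acts on $H^2(X_\C;\bV)\otimes\Q_\ell$ through an open subgroup of $\Gal(\bar k_0/k_0)$. By the choice of $s$, the class $c$ has finite orbit under $\pi_1^{\text{\'et}}(P^\circ)$, and in particular under the topological fundamental group. Lemma \ref{lem:NL} gives $c=0$.
\end{proof}

\section{Curves in very general Jacobians}\label{sec:curves}

Over a curve there are no $2$-forms, and the missing direction has to be supplied by moduli. We run the isotropy argument to first order in that direction. The $2$-form then becomes the adjoint form of Collino and Pirola \cite{CP}, and for hyperelliptic $D$ the proof below is that of \cite[Theorem 1.4]{NP}.

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Let $G$ be the group of the cover, and suppose that $h<g-2$. The curves $C$ and $D$, the action of $G$, and the non-constant map $f:D\to J(C)$ spread out to families over a smooth connected variety $S$. Since $C$ is very general, $S$ dominates $\mathcal{M}_g$. Replacing $S$ by a locally closed subvariety, we may assume that the curves $C_s$ are non-hyperelliptic and that their Kodaira--Spencer map is an isomorphism everywhere. The monodromy on $H^1(J(C_s);\C)$ has finite index in $\mathrm{Sp}_{2g}(\Z)$, so it is irreducible.

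The maps $\gamma^*f^*$, for $\gamma\in G$, span a non-zero rational representation of $G$. Its complexification contains non-zero eigenvectors
\[ e,\,e':H^1(J(C_s);\C)\longrightarrow H^1(D_s;\C) \]
with mutually inverse characters. These are flat and preserve Hodge types, and they are injective by irreducibility.

Fix a point $s$, write $D$ for $D_s$, and put $W=H^{1,0}(J(C_s))$. Let $\mathfrak{b}$ and $\mathfrak{b}'$ be the base divisors of the subspaces $e(W)$ and $e'(W)$ of $H^0(D,K_D)$. Choose a non-zero $\alpha\in W$ such that $e\alpha$ vanishes to the least possible order at each point of $\mathfrak{b}'$. Then choose $\beta\in W$, independent of $\alpha$, such that $e'\beta$ vanishes to the least possible order at each zero of $e\alpha$. Every common zero of $e\alpha$ and $e'\beta$ then lies in $\mathfrak{b}'$, and so
\begin{equation}\label{eq:gcd}
\gcd\big(\mathrm{div}(e\alpha),\mathrm{div}(e'\beta)\big)\le\mathfrak{b}.
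\end{equation}

By the infinitesimal Torelli theorem, $T_sS$ embeds in the space of symmetric maps $W\to W^*=H^{0,1}(J(C_s))$. Annihilating $\alpha$ and $\beta$ imposes $2g-1$ conditions on such a map. Hence
\[ T=\{\xi\in T_sS:\ \xi\cdot\alpha=\xi\cdot\beta=0\} \]
has dimension at least $(3g-3)-(2g-1)=g-2$. Restrict the cotangent bundle of the total space of the family to $D$, and push out along $T_s^*S\to T^*$. This gives a $G$-equivariant extension
\[ 0\to T^*\otimes\cO_D\to\cE\to K_D\to0. \]
For $w\in W$, its connecting map sends $ew$ to $\xi\mapsto e(\xi\cdot w)$, and similarly for $e'$. So $e\alpha$ and $e'\beta$ lift to sections $a$ and $b$ of $\cE$, which we may take to be eigenvectors with the same characters as $e$ and $e'$.

The image of $a\wedge b$ under the natural map $\bigwedge^2\cE\to T^*\otimes K_D$ is $G$-invariant. It is thus a linear map from $T$ to the $h$-dimensional space $H^0(D,K_D)^G$. Since $h<g-2$, it kills some $\xi\ne0$. Pushing out along $\xi$, we get an extension
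\[ 0\to\cO_D\to\cE_\xi\to K_D\to0 \]
in which $a\wedge b=0$. Hence $a$ and $b$ are sections of a single line subbundle of $\cE_\xi$. This subbundle maps isomorphically onto a subsheaf of $K_D$ containing $e\alpha$ and $e'\beta$, and by \eqref{eq:gcd} that subsheaf contains $K_D(-\mathfrak{b})$. So every element of $e(W)$ lifts to $\cE_\xi$, which means that $e(\xi\cdot W)=0$. Since $e$ is injective we get $\xi\cdot W=0$, and therefore $\xi=0$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Weil restriction}

\begin{lem}\label{lem:weil}
Let $K'/K$ be an algebraic extension of fields of characteristic zero. If the conclusion of Theorem \ref{thm:main} holds for $K'$, then it holds for $K$.
\end{lem}

\begin{proof}
The given abelian variety over $K'$ descends to an abelian variety $A_1$ over a finite subextension $K_1/K$. Since $K_1^\ab\subset (K')^\ab$, the group $A_1(K_1^\ab)$ is finite. Put $A=\Res_{K_1/K}A_1$. Then $A(K^\ab)=A_1(K_1\otimes_KK^\ab)$, and $K_1\otimes_KK^\ab$ is a finite product of abelian extensions of $K_1$. So $A(K^\ab)$ is finite.
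\end{proof}

By Lemma \ref{lem:weil} we may assume that $k$ is algebraically closed, so that $K=k(X_0)$ for a smooth connected projective variety $X_0$ over $k$.

\subsection{Two or more variables}

\begin{proof}[Proof of Theorem \ref{thm:main}, case (i)]
Embed $k_B$ in $k$. Choose a finitely generated subfield $k_0\subset k$ which contains $k_B$ and over which $X_0$ is defined, and extend the inclusion $k_B\subset\C$ to $k_0$. Let $X$ be given by Proposition \ref{prop:section}. By Proposition \ref{prop:crit}, the group $\cA(\C(X)^\ab)$ is finite.

Any countable set of points of $\cA(k(X)^\ab)$ lies in $\cA(k'(X)^\ab)$ for some countable algebraically closed field $k'$ between $k_0$ and $k$. Such a field embeds in $\C$ over $k_0$, so the set is finite. Hence $\cA(k(X)^\ab)$ is finite. Since $k(X)$ is a finite extension of $K$, Lemma \ref{lem:weil} completes the proof.
\end{proof}

\subsection{One variable}

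\begin{proof}[Proof of Theorem \ref{thm:main}, case (ii)]
Choose a cubic extension $L/K$ which is not Galois, and let $h$ be the genus of the corresponding curve. Since $L\cap K^\ab=K$, the algebra $L'=L\otimes_KK^\ab$ is a field, and it is abelian over $L$.

The hypothesis on $k$ provides a curve $C$ of genus $g=h+3$ over $k$ whose moduli point lies on no proper subvariety of $\mathcal{M}_g$ defined over $\Q$. Let $J$ be its Jacobian. Theorem \ref{thm:curves} holds for $C$, because any counterexample would be defined over a countable subfield of $k$, which embeds in $\C$. It tells us that $J(L')=J(k)$.

Let $A$ be the identity component of the kernel of the norm map $\Res_{L/K}J_L\to J_K$. This is an abelian variety of dimension $2g$. A point of $A(K^\ab)$ is a point of $J(L')=J(k)$ with norm zero, and on constant points the norm is multiplication by $3$. So $A(K^\ab)$ is contained in the finite group $J(k)[3]$.
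\end{proof}

\section{Smaller fields and larger groups}\label{sec:limits}

We end with two heuristic comments, which are not used above.

\subsection{Number fields}
A trace class is a cohomological invariant of the $0$-cycle obtained by summing $((y)-(0))\times((y')-(0))$ over Galois conjugates. This cycle lies in the Albanese kernel of $A\times A$, where $A$ is the generic fibre. The Bloch--Beilinson conjectures predict that the Albanese kernel is torsion over a number field. We therefore do not expect an obstruction of this kind for $K=\Q$, and we do not regard Theorem \ref{thm:main} as evidence against a positive answer there.

\subsection{Solvable extensions}
For a general Galois group, the plane spanned by $\chi$ and $\chi^{-1}$ is replaced by the symplectic vector space $\rho\oplus\rho^*$, where $\rho$ is an irreducible representation. Its isotropic subspaces can have dimension up to $\dim\rho$, which is unbounded already for metabelian groups. The solvable case of Zariski's conjecture, and the analogue of Theorem \ref{thm:main} for maximal solvable extensions, seem to need a further idea.

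\end{document}
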